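\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}

\title{Passing the bandwidth-one barrier for critical zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove unconditionally that more than $68.21\%$ of the non-trivial zeros of the Riemann zeta function are simple and lie on the critical line. This exceeds the ceiling $68.185\%$ computed for arguments whose only arithmetic input is Montgomery's pair correlation theorem. The proof combines a weighted rank--trace inequality for indefinite Hermitian matrices with a bound for sums over primes of length slightly greater than the height of the zeros.
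\end{abstract}

\section{Introduction}

Write $N(T)$ for the number of zeros $\rho=\beta+i\gamma$ of $\zeta(s)$ with $0<\gamma\le T$, with multiplicity. Among these, let $N_0(T)$ count the zeros with $\beta=\frac12$, and $N_0^*(T)$ the simple zeros with $\beta=\frac12$. Put
\[
 \kappa_0=\liminf_{T\to\infty}\frac{N_0(T)}{N(T)},\qquad
 \kappa_0^*=\liminf_{T\to\infty}\frac{N_0^*(T)}{N(T)}.
\]
Selberg \cite{Sel} showed that $\kappa_0>0$, and Pearce-Crump \cite{PC} has optimised Selberg's method to give $\kappa_0>0.0678$. The pair-correlation method of Alp\"oge and Furman \cite{AF} gives $\kappa_0^*>0.6725$, which Knausg\aa rd \cite{Kn} has raised to $0.67353$. We prove the following.

\begin{theorem}\label{thm:main}
We have $\kappa_0\ge\kappa_0^*>0.6821$.
\end{theorem}

\begin{remark}
The limit of the certificates that use only Montgomery's theorem is discussed in \cite[\S7.2]{AF}. Under a regularity condition on the window, it is shown in \cite{Kn} to be at most $0.68185$. Theorem~\ref{thm:main} passes this value because it uses further information about the primes. It remains far from the conjecture $\kappa_0^*=1$, and below the proportion $19/27$ known under the Riemann hypothesis \cite{BHB}.
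\end{remark}

\subsection{The method}

Measure frequencies in units of $\log T$. The zeros of height about $T$ define a Hermitian operator with kernel $g(v-u)$, and the explicit formula expresses $g(\alpha)$ through the primes near $T^{|\alpha|}$. A multiple zero, or a pair of zeros off the line, supplies at most one positive eigenvalue. The mean square of $g(\alpha)$ is known for $|\alpha|\le1$. For this reason \cite{AF} confines $u$ and $v$ to an interval of length $1$.

We use an interval of length $1.64$, cut into cells of length $\delta=1/50$. To the $j$th cell we attach a vector $\ee_j\in\R^2$, and we give the $(j,k)$ block of the operator the weight $\max(\ee_j\cdot\ee_k,0)$. The vectors turn as $j$ increases, so distant blocks receive weight zero. Our first task is to prove a rank--trace inequality with these weights. It is immediate for a positive semidefinite operator, but zeros off the line make the operator indefinite.

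The vectors turn slowly enough that the blocks with $|j-k|=50$ keep a positive weight. These involve frequencies up to $1+\delta$, and we cannot bound their Hilbert--Schmidt norm. However, the rank--trace inequality lets us cap their singular values. Our second task is to bound the capped sum. For this we write the von Mangoldt function as a divisor sum, whose mean square can be estimated beyond frequency $1$, plus products of shorter sums.

\subsection{Summary of the paper}

Section~\ref{sec:history} describes earlier work. Section~\ref{sec:matrix} proves the matrix inequality, and Section~\ref{sec:reduction} applies it to the zeros. Section~\ref{sec:mean} contains the mean values and Section~\ref{sec:corner} the bound for the boundary block. Section~\ref{sec:profile} chooses the vectors and deduces Theorem~\ref{thm:main}. The elementary integrals and finite sums needed are in Appendix~\ref{app}.

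Throughout, $x_+=\max(x,0)$, and the same notation applies to Hermitian matrices through their eigenvalues. We write $\|\cdot\|$ for the Hilbert--Schmidt norm, $n_+$ for the number of positive eigenvalues, and $X\preceq Y$ if $Y-X$ is positive semidefinite.

\section{Historical context: mollifiers and pair correlation}\label{sec:history}

\subsection{The mollifier methods}

Selberg's method counts sign changes of a mollified Hardy function; see \cite{PC} for its history. Levinson's method gives $\kappa_0>\frac13$ \cite{Lev}. Conrey \cite{Con} reached $\frac25$ by using an estimate of Deshouillers and Iwaniec \cite{DI} to admit mollifiers of length $T^{4/7-\varepsilon}$, and the method now gives more than $\frac5{12}$ \cite{PRZZ}. The off-diagonal analysis in Lemma~\ref{lem:long} is essentially Conrey's. We repeat it because our coefficients have a different shape.

\subsection{The pair-correlation method}

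Assuming the Riemann hypothesis, Montgomery \cite{Mon} proved that at least two thirds of the zeros are simple. An argument found by Claude, and verified by Alp\"oge and Furman \cite{AF}, removed the hypothesis by means of inertia and a rank--trace inequality. Lamzouri \cite{Lam} gave a second proof. The operator in Section~\ref{sec:reduction} and the count of its positive eigenvalues come from these papers. The refinements surveyed in \cite{Kn} exploit interactions between neighbouring simple zeros.

\subsection{Conditional results}

Under the Riemann hypothesis, Chirre, Gon\c calves and de Laat \cite{CGL} obtained $0.6792$ from the non-negativity of Montgomery's form factor outside $[-1,1]$. That is the idea behind discarding the negative values of $\ee_j\cdot\ee_k$, and Theorem~\ref{thm:matrix} is what allows us to do so unconditionally. Discrete mollified moments give $19/27$ under the hypothesis \cite{BHB}, and Xu \cite{Xu} has improved this to $0.7127$. Xu also mentions that a proof of the Riemann hypothesis has been announced. We have not seen that proof and do not use it.

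\section{A weighted rank--trace inequality}\label{sec:matrix}

\begin{lemma}\label{lem:block}
Let $\left(\begin{smallmatrix}X&Z\\Z^*&Y\end{smallmatrix}\right)$ be Hermitian with at most $b$ positive eigenvalues, and suppose that $X\preceq1$ and $Y\preceq1$. Then $\|Z\|^2\ge\tr X+\tr Y-b$.
\end{lemma}

\begin{proof}
Compress the first block to the positive eigenspace of $X$. This does not decrease $\tr X$ or increase $\|Z\|$, so we may take $X$ positive definite, of size $p\le b$. Put $R=X^{-1/2}Z$ and $H=\min(RR^*,1)$. The Schur complement $Y-R^*R$ has at most $b-p$ positive eigenvalues. With eigenvalues in decreasing order, Weyl's inequality gives $\lambda_{i+b-p}(Y)\le\lambda_i(R^*R)$. As $Y\preceq1$, it follows that $\tr Y\le b-p+\tr H$. Finally $\tr((1-X)(1-H))\ge0$, and so
\[
 \|Z\|^2=\tr(XRR^*)\ge\tr(XH)\ge\tr X+\tr H-p\ge\tr X+\tr Y-b.\qedhere
\]
\end{proof}

Let $G=(G_{uv})$ be a Hermitian matrix, and give each index $u$ an angle $\phi_u\in(-\frac\pi2,\frac\pi2)$. Call $u$ \emph{inner} if $|\phi_u|<\frac\pi4$, and \emph{outer} otherwise. For each outer $v$ choose $\theta_v\in[|\phi_v|,\frac\pi2)$. Put $\Omega_{uv}=\Omega_{vu}=0$ if $v$ is outer, $\phi_u\phi_v<0$ and $|\phi_u|\ge\frac\pi2-\theta_v$. For all other pairs put $\Omega_{uv}=\cos(\phi_u-\phi_v)$. When $\theta_v=|\phi_v|$ for every outer $v$, this says that $\Omega_{uv}=(\cos(\phi_u-\phi_v))_+$.

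\begin{theorem}\label{thm:matrix}
If $n_+(G)\le b$, then
\begin{equation}\label{eq:matrix}
 \sum_{u,v}\Omega_{uv}|G_{uv}|^2
 +2\sum_{v\ \mathrm{outer}}\sin\theta_v\,\sin(\theta_v-|\phi_v|)\,G_{vv}
 -2\sum_u\cos\phi_u\,G_{uu}+b\ \ge\ 0 .
\end{equation}
\end{theorem}

\begin{proof}
We rotate a quadrant through the half-plane and follow a non-negative quantity attached to the indices inside it.

Let $\frac\pi4\le\theta<\frac\pi2$, $c=\cos\theta$ and $s=\sin\theta$. Let $S$ be a set of indices with $\theta-\frac\pi2<\phi_u\le\theta$. Let $x,y$ be the diagonal matrices on $S$ with entries
\[
 x_u=\cos(\theta-\phi_u)>0,\qquad y_u=\sin(\theta-\phi_u)\ge0 .
\]
Then
\begin{equation}\label{eq:frame}
 x_ux_v+y_uy_v=\cos(\phi_u-\phi_v),\qquad cx_u+sy_u=\cos\phi_u .
\end{equation}
For Hermitian $M$ on $S$ put $M_x=x^{1/2}Mx^{1/2}$ and $M_y=y^{1/2}My^{1/2}$, and define
\[
 \Psi_\theta(M)=\|M_x\|^2-2c\tr M_x+bc^2+\|(M_y-s)_+\|^2,\qquad
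 \Phi(\theta,S)=\min_{M\preceq G|_S}\Psi_\theta(M).
\]
Since $x_u>0$, the function $\Psi_\theta$ is coercive, locally uniformly in $\theta$. Hence the minimum exists and is continuous in $\theta$. If $M\preceq G|_S$ then $n_+(M_x)\le b$. Applying $\lambda^2-2c\lambda+c^2\ge0$ to the positive eigenvalues of $M_x$ shows that
\begin{equation}\label{eq:Phi}
 \Phi(\theta,S)\ge0 .
\end{equation}

\emph{Truncation.} Define $M'\preceq M$ by $M'_x=M_x-(M_x-c)_+$. No eigenvalue of $M_y$ increases when $M$ is replaced by $M'$, so
\begin{equation}\label{eq:trunc}
 \Psi_\theta(M')\le\Psi_\theta(M)-\|(M_x-c)_+\|^2 .
\end{equation}
In particular every minimiser satisfies $M_x\preceq c$.

\emph{Rotation.} We claim that $\Phi(\theta,S)$ is non-increasing in $\theta$. Suppose that all $y_u>0$, let $M$ be a minimiser, and put $Z=x^{1/2}My^{1/2}$. We have $dx/d\theta=-y$ and $dy/d\theta=x$. Let $q_i$ be orthonormal eigenvectors of $M_y$, with eigenvalues $\mu_i$. If $\mu_i\ne0$, then $q_i^*(dM_y/d\theta)q_i=\|Zq_i\|^2/\mu_i$. Therefore, with $M$ held fixed,
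\begin{align*}
 \frac12\frac{d\Psi_\theta(M)}{d\theta}
 &=-\|Z\|^2+s\tr M_x+c\tr M_y-bcs+\sum_{\mu_i>s}(\mu_i-s)\Bigl(\frac{\|Zq_i\|^2}{\mu_i}-c\Bigr)\\
 &=-\|Z\Gamma\|^2+s\tr M_x+c\tr(\Gamma M_y\Gamma)-bcs,
\end{align*}
where $\Gamma q_i=(s/\mu_i)^{1/2}q_i$ if $\mu_i>s$, and $\Gamma q_i=q_i$ otherwise. The matrix
\[
 \begin{pmatrix}M_x/c&Z\Gamma/\sqrt{cs}\\ \Gamma Z^*/\sqrt{cs}&\Gamma M_y\Gamma/s\end{pmatrix}
\]
has the form $E^*ME$, and its diagonal blocks are $\preceq1$. By Lemma~\ref{lem:block} the derivative is at most $0$. Thus the continuous function $\Phi(\cdot,S)$ has non-positive upper right Dini derivative at every interior point, which proves the claim.

\emph{Removing an index.} Delete $u$ from $S$ and restrict the minimiser. Neither norm in $\Psi_\theta$ increases, by interlacing. So $\Phi$ increases by at most $2cx_uM_{uu}\le2cx_uG_{uu}$.

\emph{Adding an index.} Adjoin $v$ to $S$, and border the minimiser with the corresponding entries of $G$. This preserves $M\preceq G$. Now $\|(M_y-s)_+\|$ is the distance from $M_y$ to the set of Hermitian matrices $\preceq s$. Bordering the nearest such matrix with zeros, we see that the last term of $\Psi_\theta$ increases by at most the increase in $\|M_y\|^2$. By \eqref{eq:frame}, $\Phi$ increases by at most
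\begin{equation}\label{eq:add}
 2\sum_{u\in S}\cos(\phi_u-\phi_v)|G_{uv}|^2+G_{vv}^2-2\cos\phi_v\,G_{vv}+2sy_vG_{vv}.
\end{equation}

\emph{The two sweeps.} Start at $\theta=\frac\pi4$, with $S$ the set of inner indices and $M=G|_S$. By \eqref{eq:trunc}, the initial value of $\Phi$ is at most
\begin{equation}\label{eq:start}
 \|M_x\|^2-\sqrt2\tr M_x+\tfrac b2+\|(M_y-2^{-1/2})_+\|^2-\|(M_x-2^{-1/2})_+\|^2 .
\end{equation}
Let $\eta>0$ be small, and increase $\theta$. Remove each inner $u$ with $\phi_u<0$ at $\theta=\frac\pi2+\phi_u-\eta$, at a cost $O(\eta)$. Add each outer $v$ with $\phi_v>0$ at $\theta=\theta_v$, and stop after the last addition. By \eqref{eq:Phi}, the sum of \eqref{eq:start} and the terms \eqref{eq:add} is at least $-O(\eta)$.

Repeat this with every $\phi_u$ replaced by $-\phi_u$. That interchanges $x$ and $y$ in \eqref{eq:start}, so the two starting values have sum
\[
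 \sum_{u,v\ \mathrm{inner}}\cos(\phi_u-\phi_v)|G_{uv}|^2-2\sum_{u\ \mathrm{inner}}\cos\phi_u\,G_{uu}+b .
\]
For small $\eta$, the terms \eqref{eq:add} from the two sweeps are exactly the remaining terms of \eqref{eq:matrix}. Let $\eta\to0$.
\end{proof}

\section{Reduction to sums over primes}\label{sec:reduction}

Fix a small $\varepsilon>0$ and put
\[
 L=(1-\varepsilon)\log T,\quad \ell(n)=\frac{\log n}L,\quad a(n)=\frac{\Lambda(n)}L,\quad
 \delta=\frac1{50},\quad \cN=\frac{TL}{2\pi},\quad \cD=\delta\cN .
\]
We write $X\lesssim Y$ if $X\le Y+O(\varepsilon\cN)$ for all sufficiently large $T$, with an implied constant independent of $\varepsilon$. Thus $N(2T)-N(T)\lesssim\cN$. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$.

Choose smooth $\omega,\omega_1:\R\to[0,1]$, compactly supported in $(1,2)$, with $\omega=1$ on $[1+\varepsilon,2-\varepsilon]$ and $\omega_1=1$ near the support of $\omega$. Let $k_0\ge0$ have integral $1$ and a smooth Fourier transform of compact support. Put
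\[
 W(t)=\int_\R\omega(\tau/T)\,T^{-1/2}k_0\bigl(T^{-1/2}(t-\tau)\bigr)\,d\tau,
\]
and define $W_1$ in the same way from $\omega_1$. These functions are entire and take values in $[0,1]$ on $\R$. They are $O_A((T+|t|)^{-A})$ when $|\operatorname{Im}t|\le1$ and $\operatorname{Re}t\notin(T,2T)$. The same bound holds for $WW_1-W$ on all of $\R$.

Normalise the Fourier transform by $\wh F(\alpha)=\frac L{2\pi}\int F(t)e^{i\alpha Lt}\,dt$, so that $\wh{FG}=\wh F*\wh G$ and $\int|\wh F|^2=\frac L{2\pi}\int|F|^2$. Both $\wh W$ and $\wh W_1$ vanish for $|\alpha|>T^{-1/2}$ and are $O_A(TL(1+TL|\alpha|)^{-A})$. For an arithmetic function $c$ put
\[
 c^\sharp(\alpha)=\sum_n\frac{c(n)}{\sqrt n}\wh W(\alpha-\ell(n)),\qquad
 c^\flat(\alpha)=\sum_n\frac{c(n)}{\sqrt n}\wh W_1(\alpha-\ell(n)).
\]
For divisor-bounded $c_1,c_2$ and bounded $\alpha$, up to a negligible error,
\begin{equation}\label{eq:conv}
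 (c_1^\sharp*c_2^\flat)(\alpha)=(c_1*c_2)^\sharp(\alpha),
\end{equation}
where the convolution on the right is Dirichlet convolution.

Write $\gamma_\rho=(\rho-\frac12)/i$ and
\[
 g(\alpha)=\sum_{T<\gamma\le2T}W(\gamma_\rho)e^{i\alpha L\gamma_\rho},
\]
with zeros counted with multiplicity. For $|\alpha|\le2$, the remaining zeros and the pole make a negligible contribution to the explicit formula \cite[Theorem~5.12]{IK}. So, up to a negligible error,
\begin{equation}\label{eq:explicit}
 g(\alpha)=\wh{W\nu}(\alpha)-a^\sharp(\alpha)-\overline{a^\sharp(-\alpha)},\qquad
 \nu(t)=\frac1L\Bigl(\operatorname{Re}\frac{\Gamma'}\Gamma\Bigl(\frac14+\frac{it}2\Bigr)-\log\pi\Bigr).
\end{equation}
On $[T,2T]$ we have $\nu=(1-\varepsilon)^{-1}+o(1)$.

Let $I_j=[(j-1)\delta,j\delta]$, and let $G_{jk}:L^2(I_k)\to L^2(I_j)$ have kernel $g(v-u)$. This operator has finite rank. After translating the cells, it depends only on $j-k$. The \emph{boundary block} is
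\[
 C=-G_{51,1}:L^2[0,\delta]\to L^2[1,1+\delta].
\]
Put $K=2.15$. Let $C_0$ be obtained from $C$ by deleting the singular values greater than $\sqrt K$, and let $r$ be the number deleted. Let $\tau_r$ be the supremum of $\tr(PG_{11})$ over orthogonal projections $P$ of rank $r$.

We call vectors $\ee_j=(p_j,q_j)$, $-40\le j\le41$, a \emph{profile} if the following conditions hold.
\begin{itemize}
\item We have $p_j>0$ and $\ee_{1-j}=(p_j,-q_j)$.
\item The slopes $q_j/p_j$ are strictly increasing, and $q_{26}=p_{26}$.
\item We have $\ee_j\cdot\ee_k=0$ whenever $j-k=51$.
\end{itemize}
Then $\ee_j\cdot\ee_k>0$ exactly when $|j-k|\le50$. In each pair with $j-k=50$, exactly one member $i$ has $|q_i|<p_i$. We put $K_{jk}=2p_i/|\ee_i|^2$.

\begin{proposition}\label{prop:count}
Let $N=N(2T)-N(T)$ and $N^*=N_0^*(2T)-N_0^*(T)$. For any profile with $\delta\sum_jp_j=1$,
\[
 N^*\ge4g(0)-2N-\sum_{|j-k|<50}(\ee_j\cdot\ee_k)\|G_{jk}\|^2
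 -2\sum_{j-k=50}(\ee_j\cdot\ee_k)\bigl(\|C_0\|^2+K_{jk}\tau_r\bigr).
\]
\end{proposition}

\begin{proof}
Put $f_z(u)=e^{iuLz}$. The operator $G=(G_{jk})$ equals $\sum_\rho W(\gamma_\rho)f_{\gamma_\rho}f_{\overline{\gamma_\rho}}^*$, and it is Hermitian by the functional equation. Let $V$ have the $N^*$ columns $W(\gamma)^{1/2}f_\gamma$ given by the simple critical zeros. Its restriction $V_j$ to $I_j$ satisfies $\|V_j\|^2\le\delta N^*$.

Each multiple critical zero, and each pair $\{\rho,1-\bar\rho\}$ off the line, contributes to $G-VV^*$ an operator with at most one positive eigenvalue. So $n_+(G-VV^*)\le(N-N^*)/2$. Taking a Schur complement gives
\[
 n_+\begin{pmatrix}G&V\\V^*&1\end{pmatrix}\le\frac{N+N^*}2 .
\]
Attach the vector $(1,0)$ to the new block. Multiply the $(j,k)$ block of the enlarged operator by $\frac12(|\ee_j||\ee_k|)^{1/2}$, which preserves $n_+$. Restrict to the finite-dimensional spaces spanned in each cell by the $f_{\gamma_\rho}$. We apply Theorem~\ref{thm:matrix}, giving each basis vector the argument $\phi_j$ of the vector attached to its block.

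Each outer cell $o$ lies in exactly one pair with $j-k=50$, and its partner $i$ is inner. In the cell $o$, use an orthonormal basis containing the $r$ deleted singular vectors of $C$ on that side. Take $\theta_v=\frac\pi2-|\phi_i|$ for these vectors and $\theta_v=|\phi_o|$ for the others. This replaces $\|C\|^2$ by $\|C_0\|^2$ for the pair $\{i,o\}$ and changes no other weight. For the deleted vectors,
\[
 4|\ee_o|\sin\theta_v\sin(\theta_v-|\phi_o|)=2(\ee_j\cdot\ee_k)K_{jk}.
\]
Let $\mathcal E$ be the total of the last two terms subtracted in the statement. Four times \eqref{eq:matrix} gives
\[
 \mathcal E+2\sum_jp_j\|V_j\|^2+N^*\ge4\sum_jp_j\tr G_{jj}+4N^*-2(N+N^*).
\]
Since $\tr G_{jj}=\delta g(0)$ and $\sum_jp_j\|V_j\|^2\le N^*$, the result follows.
\end{proof}

\section{Mean-value estimates}\label{sec:mean}

For $n>1$ put
\[
 \Lambda_z(n)=\sum_{d\mid n}\mu(d)(z-\ell(d))_+ ,
\]
and put $\Lambda_z(1)=0$. Then $\Lambda_z(n)=a(n)$ if $\ell(n)\le z$. Graham \cite{Gra} proved that, for $1\le R_1\le R_2\le X$,
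\[
 \sum_{n\le X}\ \prod_{i=1}^2\Bigl(\sum_{d\mid n,\ d\le R_i}\mu(d)\log\frac{R_i}d\Bigr)=X\log R_1+O(X).
\]
Hence, uniformly for $z,z'\ge0$ and $X\ge1$,
\begin{equation}\label{eq:graham}
 \sum_{n\le X}\Lambda_z(n)\Lambda_{z'}(n)=\frac XL\bigl(\min(z,z',\ell(X))+O(L^{-1})\bigr).
\end{equation}

\subsection{Frequencies at most one}

\begin{lemma}\label{lem:short}
Let $c=\sum_ic_i\Lambda_{z_i}$, with a fixed number of fixed real coefficients $c_i$. Uniformly in $z_i\ge0$ and in intervals $J\subset[0,1]$,
\[
 \int_J|c^\sharp|^2\lesssim\cN\int_J\int_0^y\Bigl(\sum_ic_i\one_{t<z_i}\Bigr)^2dt\,dy .
\]
The same holds for $c^\flat$.
\end{lemma}

\begin{proof}
The points $\ell(n)$ with $n\le2e^L$ are $\gg T^\varepsilon/(TL)$ apart, so the cross terms are negligible. The diagonal is at most $\cN\sum c(n)^2/n$, summed over those $n$ for which $\ell(n)$ is within $T^{-1/2}$ of $J$. Now use \eqref{eq:graham} and partial summation.
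\end{proof}

The lemma applies to $a$, which equals $\Lambda_2$ in this range.

\begin{corollary}\label{cor:blocks}
We have $\cN\lesssim g(0)$ and
\[
 \|G_{jj}\|^2\lesssim(\delta+\delta^3/3)\cN,\qquad
 \|G_{jk}\|^2\lesssim|j-k|\delta^3\cN\quad(0<|j-k|<50).
\]
Also $\tau_r\le(1+2\varepsilon)r+h\sqrt r$, where $h^2\lesssim\delta^2\cD/3$.
\end{corollary}

\begin{proof}
The first term of \eqref{eq:explicit} is negligible for $|\alpha|>T^{-1/2}$, and the other two vanish for $|\alpha|<1/(2L)$. This gives the bound for $g(0)$ and shows that cross terms are negligible. The first term contributes $\lesssim\delta\cN$ to $\|G_{jj}\|^2$ and $o(\cN)$ to the other blocks, and it defines an operator of norm at most $\sup|W\nu|\le1+2\varepsilon$. By Lemma~\ref{lem:short}, the prime terms contribute $\lesssim\cN\int_{I_j}\int_{I_k}|v-u|\,du\,dv$ to $\|G_{jk}\|^2$. Take $h$ to be their Hilbert--Schmidt norm in $G_{11}$, and apply Cauchy--Schwarz.
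\end{proof}

\subsection{Divisor sums beyond frequency one}

\begin{lemma}\label{lem:long}
Let $f:[0,\infty)\to\R$ be continuous, piecewise polynomial and supported in $[0,\frac47]$. Put $c(n)=\sum_{d\mid n}\mu(d)f(\ell(d))$. For intervals $J\subset[0.9,1.1]$,
\[
 \int_J|c^\sharp|^2\lesssim\cN\,|J|\int_0^{4/7}f'(t)^2\,dt .
\]
This is uniform in $J$, and in $f$ when the number of pieces, the degrees and the coefficients are bounded.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, supported in $[0.8,1.2]$, and equal to $1$ near $J$. By Plancherel's theorem the left side is at most $LS/2\pi$, where
\[
 S=\int_\R W(t)^2\Bigl|\sum_nc(n)\chi(\ell(n))n^{-1/2-it}\Bigr|^2dt .
\]
It is enough to prove that $S\le T(\int\chi^2\int f'^2+o(1))$.

Let $\eta>0$ be small in terms of $\varepsilon$, and put $U(y)=\int W(t)^2e^{ity}\,dt$. On expanding the square, the pair $n,n+h$ is negligible unless $|h|\le nT^{\eta-1}$. Taylor expansion therefore gives
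\[
 S=\sum_h\sum_nc(n)c(n+h)F_h(n)+o(T),\qquad F_h(x)=\chi(\ell(x))^2\,x^{-1}U(h/x).
\]
Put $\lambda_d=\mu(d)f(\ell(d))$ and $\mathfrak S(h)=\sum_{(d_1,d_2)\mid h}\lambda_{d_1}\lambda_{d_2}/[d_1,d_2]$. We first show that
\begin{equation}\label{eq:main-term}
 S=\sum_h\mathfrak S(h)\int F_h(x)\,dx+o(T).
\end{equation}

\emph{The diagonal.} For $n>1$ we have $c(n)=\int_{(0,\infty)}\Lambda_z(n)\,df'(z)$. So \eqref{eq:graham} shows that the mean of $c(n)^2$ over $n\le X$ is $(\int f'^2+o(1))/L$, uniformly for $\ell(X)\ge0.8$. Letting $X\to\infty$ gives
\begin{equation}\label{eq:S0}
 L\,\mathfrak S(0)=\int f'^2+o(1).
\end{equation}
Partial summation now disposes of $h=0$.

\emph{The off-diagonal.} Let $h\ne0$, and localise smoothly to $n\asymp X$. Write the divisors of $n$ and $n+h$ as $gd$ and $gv$, with $(d,v)=1$. Then $h=gh'$. With $\mathrm e(x)=e^{2\pi ix}$, Poisson summation turns the sum over $n$ into
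\[
 \frac1{gdv}\sum_k\mathrm e\Bigl(-\frac{kh'\bar d}v\Bigr)\int F_h(x)\,\mathrm e\Bigl(-\frac{kx}{gdv}\Bigr)dx .
\]
The terms $k=0$ give the main term in \eqref{eq:main-term}. The others are negligible unless $|k|\le T^\eta gdv/X$.

Localise to $d\asymp D$ and $v\asymp V$, where $D,V\le Y:=e^{4L/7}$. Then $0<|kh'|\ll R:=DVT^{2\eta-1}$. Note that $Y^{7/4}=T^{1-\varepsilon}$ and $R\le Y^{1/4}$. We have $\int|F_h|\ll T$. For fixed $x$, a Mellin transform separates the variables in the last exponential at a cost $T^{O(\eta)}$. So it suffices to save a fixed power of $T$ over $DV$ in sums
\[
 \Sigma=\sum_{0<|m|\ll R}\ \sum_{v\asymp V}\alpha_m\beta_v\sum_{(d,gv)=1}\mu(d)H(d)\,\mathrm e(m\bar d/v).
\]
Here $\alpha_m$ and $\beta_v$ are bounded, $H$ is continuous and supported on $d\asymp D$, and $H(d),\,dH'(d)\ll T^{O(\eta)}$.

The sum is empty unless $D\gg T^{3/7-2\eta}$. Apply Vaughan's identity for $\mu$ \cite[\S13.4]{IK}, with both parameters equal to $Y^{1/4}$. It splits the sum over $d$ into sums over $d=d_1d_2$, with $d_1\asymp A$, $d_2\asymp B$, $AB\asymp D$ and divisor-bounded coefficients. In each of them, either $A\ll Y^{1/4}$ and $d_2$ has coefficient $1$, or $Y^{1/4}\ll A\ll Y^{1/2}$.

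In the first case, Weil's bound and completion show that the sum over $d_2$ is
\[
 \ll T^{O(\eta)}\bigl((m,v)^{1/2}V^{1/2}+(m,v)B/V\bigr).
\]
The contribution to $\Sigma$ is $\ll T^{O(\eta)}R(Y^{1/4}V^{3/2}+D)\ll DVT^{-\varepsilon+O(\eta)}$.

In the second case we separate the variables in $H(d_1d_2)$ and use \cite[Lemma~1]{DI}. This states that, for $|\xi(d_1,m)|\le1$,
\begin{multline*}
 \sum_{v\le V}\sum_{\substack{d_2\le B\\(d_2,v)=1}}\Bigl|\sum_{m\le R}\sum_{\substack{d_1\le A\\(d_1,v)=1}}\xi(d_1,m)\,\mathrm e\Bigl(\frac{m\overline{d_1d_2}}v\Bigr)\Bigr|\\
 \ll(ABRV)^{1/2+\eta}\Bigl\{(BV)^{1/2}+(A+R)^{1/4}\bigl[BV(R+A)(V+A^2)+RA^2B^2\bigr]^{1/4}\Bigr\}.
\end{multline*}
In our ranges the expression in braces is $O(Y^{7/8})$. The contribution to $\Sigma$ is therefore $\ll DVT^{-\varepsilon/2+O(\eta)}$. This proves \eqref{eq:main-term}.

\emph{The main term.} We have $\mathfrak S(h)=\sum_qy_q^2c_q(h)$, where $y_q=\sum_{q\mid d}\lambda_d/d$ and $c_q$ is Ramanujan's sum. By Poisson summation,
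\[
 \sum_hc_q(h)U(h/x)=2\pi x\sum_{(m,q)=1}W(2\pi xm/q)^2 .
\]
The terms with $m\le0$ are negligible. Thus
\[
 S=\int_T^{2T}W(t)^2\sum_qq\,y_q^2\sum_{\substack{m\ge1\\(m,q)=1}}\frac1m\,\chi\Bigl(\ell\Bigl(\frac{tq}{2\pi m}\Bigr)\Bigr)^2dt+o(T).
\]
By M\"obius inversion, the inner sum is at most
\[
 \frac{\varphi(q)}qL\int\chi^2+O\Bigl(\sum_{d\mid q}\frac{\mu(d)^2\log2d}d\Bigr)=\frac{\varphi(q)}qL\Bigl(\int\chi^2+o(1)\Bigr).
\]
Since $\sum_q\varphi(q)y_q^2=\mathfrak S(0)$, the lemma follows from \eqref{eq:S0}.
\end{proof}

\section{The boundary block}\label{sec:corner}

Let $s_i$ be the singular values of $C$, and define $Q$ by
\[
 Q\cD=\sum_i\min(s_i^2,K)=\|C_0\|^2+Kr .
\]
For comparison, equally spaced zeros would give $Q$ close to $1$.

\begin{proposition}\label{prop:corner}
If $\varepsilon$ is small and $T$ is large, then $Q\le0.634$.
\end{proposition}

The proof occupies the rest of this section.

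\subsection{A decomposition of the von Mangoldt function}

We use a variant of Vaughan's identity in which the shorter factor is always supported on prime powers. Put
\[
 P(t)=2(\tfrac47-t)_+-(\tfrac12-t)_+,\qquad \Lambda_*=2\Lambda_{4/7}-\Lambda_{1/2},\qquad z(w)=\tfrac12+\delta-w .
\]
Thus $P(0)=\frac9{14}$. Let $0\le u\le\delta$ and $\ell(n)>0.9$. The identities $\Lambda*1=\log$ and $\Lambda*\mu=-\mu\log$ give
\begin{align*}
 \tfrac9{14}a(n)+(a*\Lambda_*)(n)&=\sum_{d\mid n}\mu(d)P(\ell(d))\,\ell(n/d),\\
 \sum_{km=n}a(k)\Lambda_{z(u+\ell(k))}(m)&=-\sum_{d\mid n}\mu(d)\,\ell(d)\,(z(u)-\ell(d))_+ .
\end{align*}
Split $a=a_1+a_2$, where $a_1$ is supported on $\ell(n)\le\frac12$ and $a_2$ on $\ell(n)>\frac12$. Since $\Lambda_*=a$ when $\ell(n)\le\frac12$, the function $\Lambda_*-a_1$ is supported on $\ell(n)>\frac12$. Moreover
\[
 a*\Lambda_*=a_1*(\Lambda_*+a_2)+a_2*(\Lambda_*-a_1).
\]
Put
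\[
 b_{1,w}=\Lambda_*+a_2-2\Lambda_{z(w)},\qquad b_{2,w}=\Lambda_*-a_1-2\Lambda_{z(w)} .
\]
Subtracting twice the second identity from the first, we obtain
\begin{equation}\label{eq:identity}
 \tfrac9{14}a(n)+\sum_{i=1}^2\sum_{km=n}a_i(k)\,b_{i,u+\ell(k)}(m)=c_u(n):=\sum_{d\mid n}\mu(d)f_{u,\ell(n)}(\ell(d)),
\end{equation}
where $f_{u,\xi}(t)=(\xi-t)P(t)+2t(z(u)-t)_+$.

As in \eqref{eq:conv}, it follows that for $1\le v\le1+\delta$,
\begin{equation}\label{eq:kernel}
 \tfrac9{14}a^\sharp(v-u)+\sum_{i=1}^2\int b_{i,w}^\sharp(v-w)\,a_i^\flat(w-u)\,dw=c_u^\sharp(v-u)+O(T^{1/10}).
\end{equation}
To justify the error term, note that the term $k$ of $a_i^\flat$ is supported on $w=u+\ell(k)+O(T^{-1/2})$. Replacing $b_{i,w}(m)$ by $b_{i,u+\ell(k)}(m)$ changes it by $O(T^{-1/2+o(1)})$. Also $\sum_nn^{-1/2}TL(1+TL|v-u-\ell(n)|)^{-A}\ll T^{0.55}$. The error in \eqref{eq:kernel} has squared Hilbert--Schmidt norm $o(\cN)$.

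Define operators by the following kernels, with $u\in[0,\delta]$ and $v\in[1,1+\delta]$:
\[
\begin{array}{lll}
 A_0:\ a^\flat(w-u),& B_0:\ (\Lambda_*-2\Lambda_{z(w)})^\sharp(v-w),& 0\le w\le\delta;\\[3pt]
 A_1:\ (1-w)^{1/2}a_1^\flat(w-u),& B_1:\ (1-w)^{-1/2}b_{1,w}^\sharp(v-w),& \delta\le w\le\frac12+\delta;\\[3pt]
 A_2:\ a_2^\flat(w-u),& B_2:\ b_{2,w}^\sharp(v-w),& \frac12\le w\le\frac12+\delta .
\end{array}
\]
The endpoints $\frac12$ and $\frac12+\delta$ are to be moved outwards by $T^{-1/2}$, which affects none of the estimates. These ranges then contain the supports of the integrands in \eqref{eq:kernel}. For $w\le\delta$, the term $a_2$ of $b_{1,w}$ gives the kernel of $C$ again. Hence
\begin{equation}\label{eq:operator}
 \tfrac9{14}C=E-CA_0-B_0A_0-B_1A_1-B_2A_2,
\end{equation}
where $E$ has kernel $c_u^\sharp(v-u)+O(T^{1/10})$.

Lemma~\ref{lem:long} applies to $B_0$ and $E$. In the case of $E$, the function $f_{u,\xi}$ is linear in $\xi$, and we freeze $\xi$ on short subintervals. The other five operators involve only frequencies at most $1$, so Lemma~\ref{lem:short} applies, separately on either side of $\frac12$. The resulting integrals are evaluated in Appendix~\ref{app:integrals}. They give
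\begin{equation}\label{eq:norms}
\begin{gathered}
 \|E\|^2\lesssim0.777\,\delta\cD,\qquad \|B_1\|^2\lesssim1.277\,\cD,\qquad \|A_0\|^2\lesssim\tfrac16\delta^2\cD,\\
 \|A_0\|\|B_0\|+\|A_2\|\|B_2\|\lesssim0.00632\,\cD .
\end{gathered}
\end{equation}

\subsection{A fourth moment of the short factor}

Let $\Pi$ be the operator on $L^2[0,\delta]$ with kernel $\wh{W_1^2}(u-u')$. Since $0\le W_1\le1$, we have $0\preceq\Pi\preceq1$. Let $A$ be defined as $A_1$ is, but with $w$ starting from $0$. Then $A_1^*A_1\preceq A^*A$.

\begin{lemma}\label{lem:fourth}
Let $\lambda=2.15$ and $X=\lambda A^*A-\frac12(A_0+A_0^*)-0.15\,\Pi$. Then $\|X\|^2\lesssim0.002231\,\cD$.
\end{lemma}

\begin{proof}
Up to an error of squared norm $o(\cN)$, the kernel of $A^*A$ is
\[
 \sum_{k,k'}\frac{a_1(k)a_1(k')}{\sqrt{kk'}}\,(1-u-\ell(k))\,\wh{W_1^2}\bigl(u-u'-\ell(k'/k)\bigr).
\]
Here $k,k'\le e^{L/2}$, so distinct values of $\ell(k'/k)$ are $\gg T^\varepsilon/(TL)$ apart. The kernels of $A_0$, $A_0^*$ and $\Pi$ are also concentrated at such points. Hence distinct ratios contribute orthogonally to $\|X\|^2$, up to a negligible error. The terms of $A^*A$ in which $k\ne k'$ are powers of the same prime have squared norm $o(\cN)$, and we discard them. Three kinds of ratio remain. In treating them we use the fact that the measure with mass $a(k)^2/k$ at $\ell(k)$ tends to $x\,dx$.

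The ratio $1$ has coefficient $\lambda\alpha(u)-0.15+o(1)$, where
\[
 \alpha(u)=\int_0^{1/2}x(1-u-x)\,dx=\frac1{12}-\frac u8 .
\]
It contributes $\lesssim\cN\int_0^\delta(\lambda\alpha(u)-0.15)^2du\le0.000704\,\cD$.

Prime powers and their reciprocals occur only in $A_0+A_0^*$. They contribute $\lesssim\frac1{12}\delta^2\cD\le0.0000334\,\cD$.

Every other ratio determines $k$ and $k'$. These ratios contribute
\[
 \lesssim\lambda^2\cN\iiint(w-u)(w-u')(1-w)^2\,dw\,du\,du',
\]
where $u,u'\in[0,\delta]$ and $w-u,\,w-u'\in[0,\frac12]$. By the inequality of the means, the triple integral is at most
\[
 \delta\int_0^\delta\!\int_0^{1/2}x^2(1-u-x)^2\,dx\,du
 =\delta\int_0^\delta\Bigl(\frac{(1-u)^2}{24}-\frac{1-u}{32}+\frac1{160}\Bigr)du\le0.016152\,\delta^2 .
\]
So the last contribution is $\lesssim0.0014933\,\cD$. Adding the three bounds proves the lemma.
\end{proof}

\subsection{The capped singular values}

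\begin{proof}[Proof of Proposition~\ref{prop:corner}]
Let $Y$ have the same singular vectors as $C$, with singular values $\min(s_i,K/s_i)$, and put $M=Y^*C$. Then
\[
 Y^*Y\preceq M\preceq K,\qquad \tr M=Q\cD,\qquad \|M\|^2\le KQ\cD .
\]
Multiply \eqref{eq:operator} by $Y^*$ and take the real part of the trace. We have
\[
 |\tr(Y^*E)|\le\sqrt{Q\cD}\,\|E\|,\qquad |\tr(Y^*B_iA_i)|\le\sqrt K\,\|A_i\|\|B_i\|\quad(i=0,2),
\]
and
\[
 |\tr(Y^*B_1A_1)|\le\|B_1\|\,\|YA_1^*\|\le\frac{\|B_1\|^2}{4\lambda}+\lambda\tr(MA^*A).
\]
The terms containing $M$ combine to give
\[
 \lambda\tr(MA^*A)-\operatorname{Re}\tr(MA_0)=\tr(MX)+0.15\tr(M\Pi)\le\sqrt{KQ\cD}\,\|X\|+0.15\,Q\cD .
\]
Now
\[
 \sqrt{0.777\,\delta}+\sqrt{0.002231K}<0.194,\qquad \frac{1.277}{4\lambda}+0.00632\sqrt K<0.1578 .
\]
So, for small $\varepsilon$, \eqref{eq:norms} and Lemma~\ref{lem:fourth} yield
\[
 \bigl(\tfrac9{14}-0.15\bigr)Q\le0.194\sqrt Q+0.1578 .
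\]
This fails for every $Q\ge0.634$.
\end{proof}

\section{The profile and the critical-line proportion}\label{sec:profile}

\subsection{The choice of profile}

For $1\le j\le26$ put $\ee_j=p_j(1,\sigma_j)$. For $27\le j\le41$ put $\ee_j=q_j(\sigma_{52-j},1)$. The parameters, multiplied by $1000$, are as follows.
\[
\begin{array}{c|rrrrrrrrrrrrr}
 j&1&2&3&4&5&6&7&8&9&10&11&12&13\\\hline
 p_j&1043&1043&1041&1038&1035&1031&1026&1020&1014&1003&989&971&952\\
 \sigma_j&4&12&19&27&35&43&51&59&67&97&138&175&215
\end{array}
\]
\[
\begin{array}{c|rrrrrrrrrrrrr}
 j&14&15&16&17&18&19&20&21&22&23&24&25&26\\\hline
 p_j&929&902&872&839&803&765&724&681&634&588&541&493&445\\
 \sigma_j&257&300&346&394&445&499&555&616&682&752&827&910&1000
\end{array}
\]
\[
\begin{array}{c|rrrrrrrrrrrrrrr}
 j&27&28&29&30&31&32&33&34&35&36&37&38&39&40&41\\\hline
 q_j&438&425&409&390&366&340&311&280&247&214&178&142&107&70&33
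\end{array}
\]
Extend by $\ee_{1-j}=(p_j,-q_j)$. The slopes increase, and $\ee_j\cdot\ee_k=0$ for $j-k=51$ by construction. So this is a profile. Appendix~\ref{app:sums} gives
\begin{equation}\label{eq:sums}
\begin{gathered}
 m:=\delta\sum_jp_j=0.98962452,\qquad S_0:=\sum_j|\ee_j|^2<48.3802,\\
 S_1:=\sum_{|j-k|<50}|j-k|\,\ee_j\cdot\ee_k<39150,\\
 0.3802<S_2:=\sum_{j-k=50}\ee_j\cdot\ee_k<0.3803,\qquad
 S_3:=\sum_{j-k=50}K_{jk}\,\ee_j\cdot\ee_k<0.8052 .
\end{gathered}
\end{equation}

\subsection{The critical-line proportion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:count} to the vectors $\ee_j/m$. This rescaling multiplies each $K_{jk}$ by $m$, and $mS_3<2.1\,S_2$ by \eqref{eq:sums}. Since $2.1h\sqrt r\le0.05r+22.05h^2$, Corollary~\ref{cor:blocks} and Proposition~\ref{prop:corner} give
\[
 S_2\|C_0\|^2+mS_3\tau_r\lesssim S_2\bigl(\|C_0\|^2+Kr+22.05h^2\bigr)\lesssim0.637\,S_2\cD .
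\]
Using Corollary~\ref{cor:blocks} for the other blocks, we find that $(2-J)\cN\lesssim N^*$, where
\[
 J=\frac{(\delta+\delta^3/3)S_0+\delta^3S_1+2\delta\cdot0.637\,S_2}{m^2}
 <\frac{1.29063}{0.97935}<1.31785 .
\]
Choose $\varepsilon$ small enough. Then, for all large $T$,
\[
 N_0^*(2T)-N_0^*(T)\ge0.68214\,\bigl(N(2T)-N(T)\bigr).
\]
Summing over the intervals $(T/2^{i+1},T/2^i]$ gives $\kappa_0^*\ge0.68214$.
\end{proof}

\appendix
\section{The numerical calculations}\label{app}

\subsection{The integrals in \eqref{eq:norms}}\label{app:integrals}

\emph{The operator $E$.} By Lemma~\ref{lem:long}, we need the mean of $\int f_{u,v-u}'(t)^2\,dt$ over $u\in[0,\delta]$ and $v\in[1,1+\delta]$. We have
\[
 -f'_{u,v-u}(t)=\begin{cases}
 u+v+\frac9{14}-1.04+2t,&0<t<\frac12,\\[2pt]
 2(v+\frac47-0.52),&\frac12<t<z(u),\\[2pt]
 2(v-u+\frac47-2t),&z(u)<t<\frac47 .
 \end{cases}
\]
The three ranges contribute less than $0.6722$, $0.0451$ and $0.0594$. The total is less than $0.777$.

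\emph{The operator $B_1$.} Put $y=v-w$. For $b_{1,w}$, the inner integral in Lemma~\ref{lem:short} is
\[
 \begin{cases}
 y,&y\le\frac12,\\
 4(w-\delta)+\min\{9(y-\tfrac12),\ y+\tfrac1{14}\},&y>\frac12 .
 \end{cases}
\]
Let $F(w)$ be its mean over $v$. For $\delta\le w\le\frac12$ we have $F(w)\le\min(3w+\frac{701}{700},\,4.51-5w)$, and the two expressions agree at $w_0=\frac{307}{700}$. Also $\int_{0.5}^{0.52}F<0.0251$. Hence
\begin{align*}
 \int_\delta^{0.52}\frac{F(w)}{1-w}\,dw
 &\le\int_\delta^{w_0}\frac{3w+701/700}{1-w}\,dw+\int_{w_0}^{1/2}\frac{4.51-5w}{1-w}\,dw+\frac{0.0251}{0.48}\\
 &<0.9734+0.2504+0.0523<1.277 .
\end{align*}

\emph{The remaining operators.} The function $f$ attached to $B_0$ has $\int f'^2\le\frac12+\frac4{14}$. For $b_{2,w}$, the inner integral in Lemma~\ref{lem:short} is $4z(w)$ if $y\le\frac12$, and $\frac12+4(y-\frac12)$ otherwise. For $a$ it is the frequency itself. Thus
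\[
 \|A_0\|^2\lesssim\frac{\delta^2}6\cD,\quad \|B_0\|^2\lesssim\frac{11\delta}{14}\cD,\quad
 \|A_2\|^2\lesssim\Bigl(\frac\delta4+\frac{\delta^2}6\Bigr)\cD,\quad
 \|B_2\|^2\lesssim\Bigl(\frac\delta4+\frac{4\delta^2}3\Bigr)\cD .
\]
The two products in \eqref{eq:norms} are therefore $\lesssim0.001024\,\cD$ and $\lesssim0.005295\,\cD$.

\subsection{The sums in \eqref{eq:sums}}\label{app:sums}

For $j\ge1$ put $P_j=\sum_{i\ge j}p_i$ and $U_j=\sum_{i\ge j}q_i$. The table gives
\[
 P_1=24.740613,\quad U_1=9.801491,\quad \sum_{j=1}^{41}p_j^2=20.8595\ldots,\quad \sum_{j=1}^{41}q_j^2=3.3304\ldots,
\]
which determine $m$ and bound $S_0$. Next,
\[
 S_2=2\sum_{j=10}^{25}p_jq_{51-j}(\sigma_{j+1}-\sigma_j)=0.3802\ldots,\qquad
 S_3=4\sum_{j=10}^{25}q_{51-j}\frac{\sigma_{j+1}-\sigma_j}{1+\sigma_j^2}=0.8051\ldots.
\]
For $S_1$, sum over all pairs of cells and then remove those with $|j-k|\ge50$. This gives $S_1=2(\Sigma_1-\Sigma_2+\Sigma_3)-100S_2$, where
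\begin{align*}
 \Sigma_1&=\sum_{j=1}^{41}(2j-1)p_j(2P_1-P_j-P_{j+1})=22204.97\ldots,\\
 \Sigma_2&=\sum_{j=1}^{41}(2j-1)q_j(U_j+U_{j+1})=3682.90\ldots,\\
 \Sigma_3&=\sum_{j=12}^{41}(2j-1)(q_jU_{53-j}-p_jP_{53-j})=1071.63\ldots.
\end{align*}
Hence $S_1=39149.3\ldots$.

\begin{thebibliography}{99}
\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.
\bibitem{BHB} H. M. Bui and D. R. Heath-Brown, \emph{On simple zeros of the Riemann zeta-function}, Bull. Lond. Math. Soc. 45 (2013), 953--961.
\bibitem{CGL} A. Chirre, F. Gon\c calves and D. de Laat, \emph{Pair correlation estimates for the zeros of the zeta function via semidefinite programming}, Adv. Math. 361 (2020), 106926.
\bibitem{Con} J. B. Conrey, \emph{More than two fifths of the zeros of the Riemann zeta function are on the critical line}, J. Reine Angew. Math. 399 (1989), 1--26.
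\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Power mean-values for Dirichlet's polynomials and the Riemann zeta-function, II}, Acta Arith. 43 (1984), 305--312.
\bibitem{Gra} S. W. Graham, \emph{An asymptotic estimate related to Selberg's sieve}, J. Number Theory 10 (1978), 83--94.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Kn} K. M. Knausg\aa rd, \emph{More than 83.9\% of the zeros of the Riemann zeta function are distinct and more than 67.35\% are simple and on the critical line}, arXiv:2610.08965.
\bibitem{Lam} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.
\bibitem{Lev} N. Levinson, \emph{More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$}, Adv. Math. 13 (1974), 383--436.
\bibitem{Mon} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. 24 (1973), 181--193.
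\bibitem{PC} A. Pearce-Crump, \emph{Optimising Selberg's method for critical zeros}, arXiv:2609.15329.
\bibitem{PRZZ} K. Pratt, N. Robles, A. Zaharescu and D. Zeindler, \emph{More than five-twelfths of the zeros of $\zeta$ are on the critical line}, Res. Math. Sci. 7 (2020), article 2.
\bibitem{Sel} A. Selberg, \emph{On the zeros of Riemann's zeta-function}, Skr. Norske Vid.-Akad. Oslo I (1942), no. 10.
\bibitem{Xu} Y. Xu, \emph{Simple zeros of the Riemann zeta-function: a local multiplicity test and long mixed moments}, arXiv:2611.34546.
\end{thebibliography}

\end{document}
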